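\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}

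\title{Gaussian operator fronts in generic random quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a one-dimensional circuit of Haar-random gates, a local operator spreads behind a front that moves ballistically and broadens diffusively. Nahum, Vijay and Haah, and von Keyserlingk, Rakovszky, Pollmann and Sondhi, found this by an exact solution and conjectured that it is universal. We prove universality for brickwork circuits of independent gates, for an open and dense set of gate laws which contains every law with a density. The front obeys a central limit theorem with positive velocity and variance, and the averaged out-of-time-order commutator has an error-function profile. No invariance of the gate law is assumed, so the result covers any fixed gate perturbed by arbitrarily weak absolutely continuous noise.

Following the approach of Ganguly, Lubetzky and Martinelli to the East process, we derive the limit theorem from the ergodicity of the state behind the front. Since Pauli strings interfere, the front has no trajectory, and couplings are replaced by estimates on conditional von Neumann entropies.
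\end{abstract}
\maketitle

\section{Introduction}

Random quantum circuits serve in many-body physics as minimal models of local chaotic dynamics. Each site of $\Z$ carries a copy of $\mathbb C^q$, $q\ge2$. The layer at time $t=0,1,\dots$ places a gate on every bond $\{x,x+1\}$ with $x\equiv t \pmod 2$, and the gates are independent with a common law $\mu$ on the unitary group $U(q^2)$. Let $O_0$ be a traceless operator of finite support, and let $O_{t+1}$ be the conjugate of $O_t$ by layer $t$. We normalize the Hilbert--Schmidt norm $|\cdot|$ so that the identity has norm $1$, and take $|O_0|=1$.

Two quantities are commonly used to describe how $O_t$ spreads. First, expand $O_t$ in (generalized) Pauli strings. The squared moduli of the coefficients, averaged over the circuit, form a probability distribution on strings, and the \emph{front} $X_t$ is the rightmost non-identity site of a string with this distribution. Second, let $O'_x$ be a fixed traceless one-site operator with $|O'|=1$, placed at $x$. The averaged \emph{out-of-time-order commutator} is
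\[
\mathcal C(x,t)=\tfrac12\,\E\,\big|[O'_x,O_t]\big|^2 .
\]

When $\mu$ is the Haar measure, a gate turns any non-identity pair of Pauli operators into a uniform one, and the front is a biased random walk. In this way Nahum, Vijay and Haah~\cite{NVH} and von Keyserlingk, Rakovszky, Pollmann and Sondhi~\cite{KRPS} showed that it has velocity $(q^2-1)/(q^2+1)$ and Gaussian fluctuations of order $\sqrt t$. Both papers conjectured that ballistic motion with diffusive broadening is a general feature of chaotic dynamics in one dimension; see also the review~\cite{PV}.

Even among random circuits, the solution breaks down in two ways once $\mu$ is changed. A gate now remembers its input, so the motion of the front depends on the string behind it. Moreover, different strings interfere, so their weights no longer follow a Markov chain: $X_t$ has a law at each time, but it is not a stochastic process.

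The second difficulty disappears under suitable symmetries. Tan and Brouwer~\cite{TB1,TB2} derived drift-diffusion equations, at a physical level of rigor, for gate laws with unitary, orthogonal or symplectic invariance. Rowlands and Lamacraft~\cite{RL} reduced a strongly noisy spin chain to the Fredrickson--Andersen model. The first difficulty is familiar from such kinetically constrained models. It was overcome for the East process by Blondel~\cite{Blondel} and by Ganguly, Lubetzky and Martinelli~\cite{GLM}, and for the Fredrickson--Andersen model at high vacancy density in~\cite{BDT,Ertul}. Those proofs use either the orientation of the constraint or a comparison with a supercritical contact process, and neither is available here. We are not aware of an earlier proof that the front has a limiting velocity for any open set of gate laws.

\begin{definition*}
The law $\mu$ is \textbf{non-degenerate} if $\int U^{\otimes2}\otimes\bar U^{\otimes2}\,d\mu$ equals the same integral against $\eps\,\mathrm{Haar}+(1-\eps)\mu'$, for some $\eps>0$ and some probability measure $\mu'$.
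\end{definition*}

Non-degenerate laws form an open dense set in the weak topology, and they include every law that is not singular with respect to the Haar measure (Lemma~\ref{lem:nd}). For instance, one may take $U=U_0e^{i\delta G}$, where $U_0$ is any fixed gate, $G$ is a GUE matrix and $\delta>0$ is arbitrarily small. Some hypothesis is needed, as the swap gate shows. Our first result is that all these laws have a Gaussian front.

\begin{maintheorem}\label{th:1}
Let $\mu$ be non-degenerate. There exist $v>0$ and $\sigma>0$, depending only on $q$ and $\mu$, such that for every $O_0$, as $t\to\infty$,
\[
\E X_t=vt+O(1),\qquad \tfrac1t\operatorname{Var}(X_t)\to\sigma^2,\qquad
\frac{X_t-vt}{\sqrt t}\overset{d}{\longrightarrow}\mathcal N(0,\sigma^2).
\]
\end{maintheorem}

The plan of the proof comes from~\cite{GLM}. One shows that the system is in equilibrium from a short distance behind the front up to a distance proportional to the elapsed time. The remaining stretch is then mixed while the front is held in place. This makes the system seen from the front forget its initial condition (Theorem~\ref{th:erg}), and the limit theorem follows.

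To obtain equilibrium behind the front we use a quantum version (Proposition~\ref{prop:bal}) of the entropy argument of Holley and Stroock~\cite{HS}; see~\cite{MST,MT} for recent classical uses. It shows that little entropy crosses the boundary of a well-chosen interval, while any interface inside the interval produces entropy at a positive rate. This is what forces the front to advance. In place of the coupling in~\cite{GLM} we use an approximate renewal decomposition, in the spirit of Nummelin's splitting~\cite{Num}.

The same estimates identify the commutator. Let $\tilde v,\tilde\sigma$ be the constants of Theorem~\ref{th:1} for the mirror image of $\mu$, and let $\Phi$ be the standard normal distribution function.

\begin{maintheorem}\label{th:2}
Let $\mu$ be non-degenerate. For every $O_0$ and $O'$,
\[
\lim_{t\to\infty}\ \sup_{x\in\Z}\ \Big|\,\mathcal C(x,t)-\Phi\Big(\frac{vt-x}{\sigma\sqrt t}\Big)\,\Phi\Big(\frac{\tilde vt+x}{\tilde\sigma\sqrt t}\Big)\Big|=0 .
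\]
\end{maintheorem}

\begin{remark*}
The conjecture in~\cite{NVH,KRPS} also covers deterministic Floquet and Hamiltonian dynamics, about which we prove nothing. In particular, we do not control $v$ and $\sigma$ as the noise tends to zero. Our results concern averages over the circuit, and it would be interesting to have their analogues for a typical realization.
\end{remark*}

\section{Preliminaries and tools for the averaged circuit}

\subsection{Setup and notation}
Let $\fh$ be the space of $q\times q$ matrices with the normalized Hilbert--Schmidt product, and let $e\in\fh$ be the identity matrix. The completion of the space of local operators is the Hilbert space $\cH=\bigotimes_{x\in\Z}\fh$, with reference vector $e$ at each site. We regard $O_t$ as a unit vector of $\cH$. From now on, \emph{operators, states and traces refer to $\cH$}.

A gate $U$ acts on $\fh\otimes\fh$ by the unitary $V_U:O\mapsto UOU^*$, which fixes $e\otimes e$. Thus layer $t$ is a random unitary $\bV_t$ of $\cH$. A \emph{state} is a density matrix on finitely many sites, tensored with $e$ elsewhere. We write $\rho(Q)=\tr(\rho Q)$ and
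\[
\rho_t=P_t\rho=\E\big[\bV_{t-1}\cdots\bV_0\,\rho\,\bV_0^*\cdots\bV_{t-1}^*\big].
\]
The dual of $P_t$ is $P_t^*$, and $\|\cdot\|,\|\cdot\|_1,\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. The constants $c,C>0$ depend only on $q,\mu$ and may change from line to line. Translation by one site exchanges even and odd layers, so estimates that are uniform in the state and the position can be applied from any starting time.

Intervals are subsets of $\Z$. We put $B(z,k)=[z-k,z+k]$, and $\La^m$ is the set of sites within distance $m$ of $\La$. Let $Z_\La$ be the projection on the vectors equal to $e$ on $\La$ (``$\La$ is empty''), and let $A_\La=1-Z_\La$ (``$\La$ is active''). These projections commute. Hence a state makes the set of active sites a random finite set, and we use probabilistic notation for functions of this set. Two such functions, defined on the invariant subspace $\cH_0=A_\Z\cH$, are
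\[
X=\text{the rightmost active site},\qquad \xi_z=\text{the distance from $z$ to the nearest active site}.
\]
Statements involving them concern states on $\cH_0$. We write $\Pi_y$ and $\Pi_I$ for the projections on $\{X=y\}$ and $\{X\in I\}$. If $\rho$ is the pure state of $O_0$, then $X_t$ has the law of $X$ under $\rho_t$.

For finite $\La$, let $\pi_\La$ be the maximally mixed state on $\fh^{\otimes\La}$, which plays the role of equilibrium. Let $\pi^*_\La$ be the maximally mixed state on the range of $A_\La$. Let $\cT_\La$ be the channel given by one Haar-random unitary on the sites of $\La$, and let $\cD_\La$ be complete depolarization. By Schur's lemma,
\begin{equation}\label{eq:twirl}
\cT_\La\rho=Z_\La\rho Z_\La+\pi_\La^*\otimes\tr_\La(A_\La\rho A_\La),\qquad\text{while}\qquad \cD_\La\rho=\pi_\La\otimes\tr_\La\rho .
\end{equation}
In particular, for every state,
\begin{equation}\label{eq:TD}
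\|\cT_\La\rho-\cD_\La\rho\|_1\le 2\rho(Z_\La)+2q^{-2|\La|}.
\end{equation}
The quantity $\|\rho-\cD_\La\rho\|_1$ is subadditive in $\La$, and it at most doubles when $\La$ is replaced by a subset.

We need one result on Haar circuits. The maps $\cT_\La$ are orthogonal projections for $\|\cdot\|_2$. For an interval $I$, the sum of $\id-\cT_{\{x,x+1\}}$ over the bonds of $I$ has the range of $\cT_I$ as its kernel, and its spectral gap is at least some $\gamma_q>0$ that does not depend on $I$ \cite[Theorem~5]{BHH}. Let $\cT'$ and $\cT''$ be the products of the maps $\cT_{\{x,x+1\}}$ over the bonds of $I$ of each of the two parities. The detectability lemma~\cite{AALV,AAV} then gives
\begin{equation}\label{eq:gap}
\|\cT'\cT''-\cT_I\|_{2\to2}\le(1+\gamma_q/4)^{-1/2}<1 .
\end{equation}

For a law $\mu$ on $U(q^n)$ put $\cG_\mu\rho=\int V_U\rho V_U^*\,d\mu$. Let $\cK_n$ be the compact convex set of all these channels.

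\begin{lemma}\label{lem:nd}
If $\mu$ is not singular with respect to the Haar measure, then $\cG_\mu$ lies in the relative interior of $\cK_n$. A law $\mu$ on $U(q^2)$ is non-degenerate if and only if $\cG_\mu$ lies in the relative interior of $\cK_2$.
\end{lemma}
\begin{proof}
Suppose that $\cG_\mu$ is on the relative boundary. Then some real affine functional is non-negative on $\cK_n$, is not identically zero there, and vanishes at $\cG_\mu$. Its value at $\cG_{\delta_U}$ is a nonzero real-analytic function on the connected group $U(q^n)$. The zero set of this function is Haar-null and carries $\mu$, so $\mu$ is singular.

In particular the Haar channel is a relative interior point. The relative interior therefore consists exactly of the convex combinations that give this channel positive weight.
\end{proof}

For a non-degenerate $\mu$ we can thus write $\cG_\mu=\eps\,\id+\eps\,\cG_{\mathrm{Haar}}+(1-2\eps)\cG_{\mu'}$ with $\eps>0$. Since $P_t$ depends on $\mu$ only through $\cG_\mu$, we assume from now on that
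\begin{equation}\label{eq:mu}
\mu=\eps\,\delta_{1}+\eps\,\mathrm{Haar}+(1-2\eps)\mu' .
\end{equation}

\subsection{Finite speed of propagation and loss of coherence}
A product $V$ of $m$ layers has the following two properties for every $\La$, and so does $V^*$. Conjugation by $V$ takes operators supported in $\La$ to operators supported in $\La^m$, and $V$ maps $Z_{\La^m}\cH$ into $Z_\La\cH$. We say that such a unitary has \emph{depth} $m$. It maps $A_\La\cH$ into $A_{\La^m}\cH$, and it changes $X$ and $\xi_z$ by at most $m$.

The next lemma says that an interval can be isolated and fully mixed with positive probability.

\begin{lemma}\label{lem:iso}
For every $L\ge2$ there exist an even $m$ and $\delta>0$ with the following property. Consider a family of disjoint, non-adjacent intervals of $L$ sites, and let $\cS$ contain each of them independently with probability $\delta$. Then $P_m=\E\Psi_\cS$, where $\Psi_\cS$ is an average of conjugations by unitaries of depth $m$. Moreover, $\Psi_\cS$ is the tensor product of the maps $\cT_J$, $J\in\cS$, and of channels acting on the components of the remaining set of sites. The construction commutes with even translations.
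\end{lemma}
\begin{proof}
Let $J$ be in the family. By~\eqref{eq:mu}, with probability $\eps^{(L+1)m/2}$ all the gates inside $J$ during $m$ layers are drawn from the Haar component, and all those on its two boundary bonds from the identity component. These events are independent for different $J$.

On this event the channel on $J$ is $(\cT'\cT'')^{m/2}$, which tends to $\cT_J$ by~\eqref{eq:gap}. By Lemma~\ref{lem:nd}, for some large $m\ge L$ it equals $\frac12\cT_J+\frac12\cG$ with $\cG\in\cK_L$. We choose between the two terms by a fair coin, and put $J$ in $\cS$ if the first is chosen.
\end{proof}

We also need to know that superpositions of distant fronts decay.

\begin{lemma}\label{lem:coh}
Let $(E_j)$ be the spectral projections of $X$ or of $\xi_z$. If $\omega=E_j\omega E_{j'}$ is of trace class, then
\[
\|P_t\omega\|_1\le Ce^{-c\min(t,|j-j'|)}\|\omega\|_1 .
\]
\end{lemma}
\begin{proof}
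Assume $k:=|j-j'|-1\ge1$. By the singular value decomposition, and taking adjoints if necessary, we may suppose that $\omega=|\phi\rangle\langle\psi|$ with $\phi\in A_\La\cH$ and $\psi\in Z_{\La^k}\cH$. Here $\La$ is a half-line or a ball.

The gates of the first layer that meet $\La$ fix $\psi$. Averaging over them therefore applies $\bar V=\int V_U\,d\mu$ to $\phi$ on each of their bonds. By~\eqref{eq:mu}, $\bar V$ fixes $e\otimes e$ and preserves its orthogonal complement, where it has norm at most $1-\eps$. Since $\phi\in A_\La\cH$, the norm of $\phi$ is multiplied by at most $1-\eps$.

Hence $P_1\omega$ is an average of operators $|\phi'\rangle\langle\psi'|$ of trace norm at most $(1-\eps)\|\omega\|_1$, with $\phi'\in A_{\La^1}\cH$ and $\psi'\in Z_{\La^{k-1}}\cH$. The argument can be used $\min(t,\lceil k/2\rceil)$ times, and the remaining layers are contractions.
\end{proof}

\subsection{Local relaxation to equilibrium}
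Let $S$ denote the von Neumann entropy, and $D$ the relative entropy. We measure the distance from equilibrium in $\La$, given the rest of the system, by
\[
h_\La(\rho)=D(\rho\,\|\,\cD_\La\rho)=|\La|\log q^2-S(\rho)+S(\rho|_{\La^c}),
\]
where $\rho|_{\La}$ is the marginal on $\La$. The following facts are standard consequences of data processing and of the Araki--Lieb and Pinsker inequalities (see~\cite{Wilde}).
\begin{enumerate}[(a)]
\item $0\le h_\La\le C|\La|$. Also, $h_\La$ is increasing and subadditive in $\La$, and channels acting on $\La^c$ do not increase it.
\item $\big|h_\La(\rho)-|\La|\log q^2\big|\le S(\rho|_\La)$.
\item $h_\La(\rho)\ge\rho(Z_\La)\,|\La|\log q^2-\log2$.
\item If $\cT$ is a product of maps $\cT_\La$ over disjoint sets, then
\[
S(\cT\rho)-S(\rho)=D(\rho\|\cT\rho)\ge\tfrac12\|\rho-\cT\rho\|_1^2 .
\]
\end{enumerate}
We also use the Alicki--Fannes inequality~\cite{AF}, in the following form.
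\begin{enumerate}[(a)]\setcounter{enumi}{4}
\item The conditional entropies of one site given any set of other sites, in two states $\rho$ and $\rho'$, differ by at most $C\|\rho-\rho'\|_1^{1/2}$.
\end{enumerate}

\begin{proposition}\label{prop:bal}
Let $\rho$ be a state, $z\in\Z$, $1\le w\le L$ and $T\ge1$. There exists $k\in[L,L+w)$ such that, for all $t\le T$,
\[
h_{B(z,k)}(\rho_t)+c\sum_{s=0}^t\|\rho_s-\cT_{B(z,L)}\rho_s\|_1^4\ \le\ h_{B(z,k)}(\rho)+C(L+T)w^{-1/4}.
\]
\end{proposition}
\begin{proof}
Take $z=0$ and write $h_k(t)=h_{B(0,k)}(\rho_t)$. For each $j\ge0$, layer $t$ contains exactly one of the bonds $\{j,j+1\}$ and $\{-j-1,-j\}$. Denote its channel by $\cG_j$ and its Haar channel by $\cT_j$, so that $\cG_j\cT_j=\cT_j\cG_j=\cT_j$. We apply these channels from the inside out, and set
\[
\omega_j=\cG_{j-1}\cdots\cG_0\,\rho_t,\qquad d_j(t)=S(\omega_{j+1})-S(\omega_j).
\]
By~\eqref{eq:mu}, concavity of $S$ and (d),
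\begin{equation}\label{eq:diss}
d_j(t)\ge\eps D(\omega_j\|\cT_j\omega_j),\qquad \|\omega_{j+1}-\omega_j\|_1\le2\|\omega_j-\cT_j\omega_j\|_1\le Cd_j(t)^{1/2}.
\end{equation}

\emph{Step 1: the flux of entropy.} A gate with $j<k$ lowers $h_{B(0,k)}$ by exactly $d_j(t)$, and a gate with $j>k$ does not raise it. The gate $j=k$ does not lower the total entropy, and it acts on only one site of $B(0,k)^c$. It thus changes the entropy of $B(0,k)^c$ only through the conditional entropy of that site given the rest of $B(0,k)^c$. By (e) and~\eqref{eq:diss},
\begin{equation}\label{eq:flux}
h_k(t+1)+\sum_{j<k}d_j(t)\le h_k(t)+C\min\big(1,d_k(t)^{1/4}\big).
\end{equation}
Summing over $t<T$ with $k=L+w$ gives $\sum_{t<T}\sum_{j<L+w}d_j(t)\le C(L+T)$. So some $k\in[L,L+w)$ has $\sum_{t<T}d_k(t)\le C(L+T)/w$. Put $d(s)=\sum_{j<L}d_j(s)$. For this $k$, \eqref{eq:flux} and H\"older's inequality yield
\begin{equation}\label{eq:bal}
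h_k(t)+\sum_{s<t}d(s)\le h_k(0)+C(L+T)w^{-1/4}\qquad(t\le T).
\end{equation}

\emph{Step 2: small entropy production implies local equilibrium.} Let $\cT'=\cT_{L-1}\cdots\cT_0$, formed with the bonds of layer $t$. The channel $\cT_{j-1}\cdots\cT_0$ commutes with $\cT_j$ and has the same value on $\omega_j$ as on $\rho_t$. Telescoping (d) and using data processing, we get
\[
S(\cT'\rho_t)-S(\rho_t)\le\sum_{j<L}D(\omega_j\|\cT_j\omega_j)\le d(t)/\eps .
\]
Hence $\|\rho_t-\cT'\rho_t\|_1\le Cd(t)^{1/2}$. The same bound holds for $\rho_{t+1}$, because $\cT'$ commutes with the channel of layer $t$. In the same way $\|\rho_{t+1}-\cT''\rho_{t+1}\|_1\le Cd(t+1)^{1/2}$, where $\cT''$ is formed with the bonds of layer $t+1$.

Let $g=\sqrt{\rho_{t+1}}$. The range of $\cT'$ is a $*$-algebra, so it contains $\sqrt{\cT'\rho_{t+1}}$. The Powers--St\o rmer inequality $\|\sqrt\rho-\sqrt{\rho'}\|_2^2\le\|\rho-\rho'\|_1$ \cite{PS} then gives $\|g-\cT'g\|_2\le Cd(t)^{1/4}$, and similarly for $\cT''$. With $I=B(0,L)$, we obtain from~\eqref{eq:gap} that
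\[
\|g-\cT_Ig\|_2\le C\|g-\cT'\cT''g\|_2\le C\big(d(t)+d(t+1)\big)^{1/4}.
\]
For each unitary $V$ in the average defining $\cT_I$,
\[
\|g^2-Vg^2V^*\|_1\le2\|g-VgV^*\|_2\le4\|g-\cT_Ig\|_2 .
\]
Thus $\|\rho_{t+1}-\cT_I\rho_{t+1}\|_1^4\le C(d(t)+d(t+1))$. We insert this in~\eqref{eq:bal} and absorb the terms $s=0$ and $s=t$ in the error.
\end{proof}

\subsection{Empty intervals close at linear speed}
The channel $\cT_\La$ preserves the empty state, so Proposition~\ref{prop:bal} does not by itself rule out long empty intervals. We first show that activity cannot recede ballistically.

\begin{lemma}\label{lem:pers}
As $t\to\infty$, the probability under $\rho_t$ that no site within distance $t^{9/10}$ of $\La$ is active tends to $0$. The convergence is uniform over finite sets $\La$ and states $\rho$ supported on $A_\La\cH$.
\end{lemma}
\begin{proof}
\emph{Step 1: a large droplet survives.} We claim that if $\omega=\cD_{B(z,2L)}\omega$ is a state, then
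\begin{equation}\label{eq:drop}
\omega_t\big(Z_{B(z,\,2L+Ct^{8/9})}\big)\le CL^{-1/32}\qquad\text{for all }t.
\end{equation}
Let $T=\lceil L^{9/8}\rceil$. Proposition~\ref{prop:bal} with $w=L$ gives $k\in[L,2L)$ such that $h_{B(z,k)}(\omega_t)\le CL^{7/8}$ for $t\le T$. By (c),
\begin{equation}\label{eq:drop2}
\omega_t(Z_{B(z,2L)})\le CL^{-1/8}\qquad(t\le T).
\end{equation}
Now apply the proposition with radius $4L$ and $w=L$. Its right side is at most $CL$, so some $t\in[T/2,T]$ has $\|\omega_t-\cT_{B(z,4L)}\omega_t\|_1\le CL^{-1/32}$. By~\eqref{eq:TD} and~\eqref{eq:drop2}, the same bound holds with $\cD_{B(z,4L)}$.

Replace $\omega_t$ by $\cD_{B(z,4L)}\omega_t$ and repeat with $2L$, $4L$, and so on. The replacements cost at most $CL^{-1/32}$ in total. For $i\ge1$, the stage with parameter $2^iL$ starts no earlier than time $\frac12(2^{i-1}L)^{9/8}$. Applying~\eqref{eq:drop2} to the stage that contains $t$ proves~\eqref{eq:drop}.

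\emph{Step 2: a droplet is created.} Fix $L$, and take $m,\delta$ from Lemma~\ref{lem:iso} for intervals of $4L+1$ sites. Tile $\Z$ by such intervals and color them alternately with two colors. For one of the colors, with probability at least $1/2$ under $\rho$, some tile of that color meeting $\La$ is active. Apply Lemma~\ref{lem:iso} to the tiles of that color that meet $\La$.

By~\eqref{eq:twirl}, $\rho_m$ is a sum of positive operators of the form $\pi_J^*\otimes\omega'$, of total trace at least $\delta/2$, and of a positive remainder. The remainder is dominated by $\rho_m$, so it is supported on $A_{\La^m}\cH$ and can be treated in the same way. After $K$ rounds the remainder has trace at most $(1-\delta/2)^K$, and all the tiles used are centered within distance $Km+2L$ of $\La$.

Since $\|\pi^*_J-\pi_J\|_1=2q^{-2|J|}$, we can apply~\eqref{eq:drop} to each droplet. For all $t$ large enough in terms of $K$ and $L$, the probability in the lemma is at most $CL^{-1/32}+(1-\delta/2)^K$. Choose $L$ and then $K$ large.
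\end{proof}

\begin{proposition}\label{prop:hole}
There exist $\theta,\gamma>0$ such that, if $\rho$ is supported on $\{\xi_z\le r\}$, then for all $t,\ell\ge0$,
\[
\rho_t(\xi_z\ge\ell)\le Ce^{-\theta\ell}\big(1+e^{\theta r-\gamma t}\big).
\]
\end{proposition}
\begin{proof}
Take $z=0$ and write $\xi=\xi_0$. Let $T$ be large and $W=\lfloor\sqrt T\rfloor$. Until the last sentence of the proof, constants do not depend on $T$.

\emph{Step 1: a drift for localized states.} We claim that if $j\ge4T$ and $\rho$ is supported on $\{j\le\xi<j+W\}$, then
\begin{equation}\label{eq:drift}
\rho_T(\xi)\le j-c_1T .
\end{equation}
Fix a small $\alpha>0$ and put $w=\lceil\alpha T\rceil$. Up to time $T$ we have $j-T\le\xi\le j+2T$. By Lemma~\ref{lem:pers} with $\La=\{x:j\le|x|<j+W\}$,
\begin{equation}\label{eq:noretreat}
\rho_t(\xi>j+w)=o(1)\qquad\text{for }T/2\le t\le T,
\end{equation}
where $o(1)$ refers to $T\to\infty$ and is uniform in $j$ and $\rho$.

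Let $z_\pm=\pm(j-T-1)$ and $I_\pm=B(z_\pm,T+1+w)$. For $t\le T$ the site $z_\pm$ is empty under $\rho_t$. Under $\cT_{I_\pm}\rho_t$ it is active with probability at least $\frac12\rho_t(A_{I_\pm})$. By~\eqref{eq:noretreat}, $\rho_t(A_{I_+})+\rho_t(A_{I_-})\ge1-o(1)$ for $T/2\le t\le T$. Consequently
\[
\sum_\pm\sum_{t\le T}\|\rho_t-\cT_{I_\pm}\rho_t\|_1^4\ge cT .
\]
Proposition~\ref{prop:bal} and (b) now provide balls $B_\pm$, with $I_\pm\subset B_\pm\subset I_\pm^w$, such that
\[
cT\le\sum_\pm\big[S(\rho|_{B_\pm})+S(\rho_T|_{B_\pm})\big]+o(T).
\]

The von Neumann entropy is at most the Shannon entropy of a measurement in a product basis containing $e$. Given $\xi$, all but at most $(j-\xi)^++2w$ specified sites of $B_\pm$ are empty. Also, $\xi$ takes at most $3T+1$ values. Hence
\[
cT\le C\rho_T\big((j-\xi)^+\big)+C\alpha T+o(T),
\]
with $c,C$ independent of $\alpha$. On the other hand, $\rho_T((\xi-j)^+)\le\alpha T+o(T)$ by~\eqref{eq:noretreat}. A small enough $\alpha$ gives~\eqref{eq:drift}.

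\emph{Step 2: an operator inequality.} Let $\theta=\beta/T$ with $\beta\le1/2$, and set $F=e^{\theta\xi}$ and $G=P_T^*F$. For $\rho$ as in Step~1,
\[
\rho(G)\le e^{\theta j}(1-c_1\beta+4\beta^2)=e^{\theta j}(1-2c_2),
\]
where we fix $\beta$ so that $c_2>0$. If instead $j<4T$, then $\rho(G)\le e^3$.

Let $(E_j)$ be the spectral projections of $\xi$. Partition its values into intervals of length $W$, keep only the corresponding diagonal blocks of $G$, and average over the $W$ such partitions. The resulting operator $\bar G$ satisfies, in the sense of quadratic forms,
\[
\bar G\le(1-2c_2)F+e^3,\qquad G-\bar G=\sum_{j,j'}\min\Big(1,\frac{|j-j'|}W\Big)E_jGE_{j'} .
\]
The block $E_jGE_{j'}$ vanishes when $|j-j'|>2T$. Otherwise, Lemma~\ref{lem:coh} and duality give $\|E_jGE_{j'}\|\le Ce^{\theta(j+j')/2}e^{-c|j-j'|}$. By Schur's test, $G-\bar G\le(C/W)F$.

We now fix $T$ so large that $P_T^*F\le(1-c_2)F+e^3$. Iterating this inequality, using that $\xi$ changes by at most $T$ in the remaining layers, and applying Markov's inequality completes the proof.
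\end{proof}

We deduce that a region without long empty intervals decouples from everything else, in a time shorter than its length.

\begin{corollary}\label{cor:bulk}
Let $R$ be a multiple of $4$ and $\ell=\lceil\sqrt R\rceil$. Let $\eta$ be the probability under $\rho$ that $\xi_y>\ell$ for some $y\in B(z,3R/2)$. If $s,s'$ are independent and uniform in $[0,R/4)$, then
\[
\E_{s,s'}\|\rho_{s+s'}-\cD_{B(z,R)}\rho_{s+s'}\|_1\le C(\eta+1/R)^{1/256}.
\]
\end{corollary}
\begin{proof}
We may assume that $R$ is large. Let $y\in B(z,3R/2)$ and let $E$ be the projection on $\{\xi_y\le\ell\}$. Since $\rho\le2E\rho E+2(1-E)\rho(1-E)$, Proposition~\ref{prop:hole} gives
\begin{equation}\label{eq:later}
\rho_t(Z_{B(y,2\ell)})\le2\eta+Ce^{-\theta\ell}\qquad\text{for all }t.
\end{equation}
Proposition~\ref{prop:bal} with $L=w=2\ell$ and $T=R/4$ gives $\E_s\|\rho_s-\cT_{B(y,2\ell)}\rho_s\|_1\le CR^{-1/32}$. Put $\eta'=\eta+R^{-1/32}$. By~\eqref{eq:TD} and~\eqref{eq:later}, $\E_s\|\rho_s-\cD_{\{y\}}\rho_s\|_1\le C\eta'$. By (e) and the subadditivity in (a),
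\[
\E_s\,h_{B(z,3R/2)}(\rho_s)\le CR\sqrt{\eta'} .
\]
Now apply Proposition~\ref{prop:bal} to $\rho_s$, with $L=R$, $w=R/2$ and $T=R/4$. This gives
\[
\E_{s,s'}\|\rho_{s+s'}-\cT_{B(z,R)}\rho_{s+s'}\|_1^4\le C\sqrt{\eta'}+CR^{-1/4}.
\]
Using~\eqref{eq:TD} and~\eqref{eq:later} once more completes the proof.
\end{proof}

\section{The state behind the front}

Because of interference, an observable seen from the front need not commute with $X$. We say that a bounded operator $Q$ on $\cH_0$ has \emph{range} $n$ if $\Pi_yQ\Pi_{y'}$ vanishes for $|y-y'|>n$, and is otherwise supported in $[\min(y,y')-n,\infty)$. Ranges add under products. Multiplication by a bounded function of $X$ does not increase the range, and conjugation by a unitary of depth $m$ increases it by at most $2m$.

Let $\fA_n$ be the space of operators of range $n$ that are invariant under even translations. Let $\fA$ be the norm closure of $\bigcup_n\fA_n$; it is a $*$-algebra. The evolution over one period, $\cP=P_2^*$, maps $\fA_n$ into $\fA_{n+4}$. The main result of this section is that a window of length $n$ behind the front forgets the initial state in a time of order $n$.

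\begin{theorem}\label{th:erg}
There exist an integer $K$ and a sequence $\eps_n\to0$ such that $M_n=\frac1n\sum_{k=Kn}^{(K+1)n-1}\cP^k$ satisfies
\[
\min_{\lambda\in\mathbb C}\|M_nQ-\lambda\|\le\eps_n\|Q\|\qquad\text{for all }Q\in\fA_n .
\]
\end{theorem}

No rate is needed here. Since $K$ is fixed, iteration turns this bound into a decay faster than any power, and we get the following.

\begin{corollary}\label{cor:poi}
For every $Q\in\fA$, the averages $\frac1k\sum_{i<k}\cP^iQ$ converge in norm to a scalar $\nu(Q)$. If $Q\in\fA_n$ for some $n$, then
\[
Q-\nu(Q)=u-\cP u,
\]
where $u=\sum_iu_i$ with $u_i\in\fA_{r_i}$ and $\sum_ir_i^p\|u_i\|<\infty$ for every $p\ge0$.
\end{corollary}

The proof of Theorem~\ref{th:erg} rests on three properties of the evolved state: the front leaves no long empty intervals, its coherence length is bounded, and the region behind it is in equilibrium. For the second property, define
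\[
\kappa(\rho)=\sum_{y,y'}|y-y'|\,\|\Pi_y\rho\Pi_{y'}\|_1 .
\]
For the third, given a partition of $\Z$ into cells $I=[a,a+r)$, define
\[
\Delta_{r,n}(\rho)=\sum_I\big\|(\id-\cD_{[a-3n,\,a-r)})(\Pi_I\rho\Pi_I)\big\|_1 .
\]

\begin{theorem}\label{th:front}
There is a constant $C_*$ such that the following hold for every state $\rho$ on $\cH_0$.
\begin{enumerate}[(i)]
\item If $\rho$ is supported on $\{X\le z\}$, then $\rho_t(X>z,\ \xi_z\ge\ell)\le Ct^2e^{-\theta\ell}$.
\item If $\rho$ is supported on at most $t^3$ consecutive values of $X$, then $\kappa(\rho_t)\le C$.
\item If $r\ge4$ is a power of $2$, $n\ge r$ and $t_0\ge C_*n$, then for every partition into cells of length $r$,
\[
\frac1n\sum_{t_0\le t<t_0+n}\Delta_{r,n}(\rho_t)\le Cr^{-1/256}.
\]
\end{enumerate}
\end{theorem}

\subsection{Equilibrium and coherence near the front: Proof of Theorem~\ref{th:front}}
For (i) we may take $\rho$ pure, with vector $\psi_0$. Put $\psi_{s+1}=\bV_s\psi_s$ and $\Pi=\Pi_{(z,\infty)}$. Since $\Pi\psi_0=0$,
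\[
\Pi\psi_t=\sum_{s<t}\bV_{t-1}\cdots\bV_{s+1}\chi_s,\qquad \chi_s=\Pi\bV_s(1-\Pi)\psi_s-(1-\Pi)\bV_s\Pi\psi_s .
\]
The vector $\chi_s$ has norm at most $1$, is supported on $\{z\le X\le z+1\}$, and is independent of the later layers. The Cauchy--Schwarz inequality and Proposition~\ref{prop:hole} with $r=1$ give (i).

\medskip
For (ii), let $N_j(\omega)=\sum_y\|\Pi_y\omega\Pi_{y+j}\|_1$. This is the trace norm of a Fourier coefficient of $\alpha\mapsto e^{i\alpha X}\omega e^{-i\alpha X}$, so $N_j(\omega)\le\|\omega\|_1$. Put $s=\min(t,\lfloor|j|/4\rfloor)$. Only the blocks $\Pi_y\rho_{t-s}\Pi_{y+j'}$ with $|j'-j|\le2s$ contribute to $N_j(\rho_t)$, and these have $|j'|\ge s$. By Lemma~\ref{lem:coh},
\[
N_j(\rho_t)\le C(4s+1)e^{-cs}.
\]
Moreover, $N_j(\rho_t)=0$ for $|j|>t^3+2t$. Summing $|j|N_j(\rho_t)$ over $j$ proves (ii).

\medskip
For (iii) we first show that there is an integer $C_1$ such that, for every state on $\cH_0$,
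\begin{equation}\label{eq:dense}
\rho_t\big(\xi_y\ge\ell\text{ for some }y\in[X-R,X]\big)\le CR^4e^{-\theta\ell}\qquad(1\le\ell\le R,\ t\ge C_1R).
\end{equation}
Since the state is arbitrary, we may take $t=C_1R$. Let $G$ be the image under $P_t^*$ of the projection on this event. It is positive, and $\Pi_yG\Pi_{y'}=0$ for $|y-y'|>2t$. Hence $\|G\|\le(4t+1)\sup_y\|\Pi_yG\Pi_y\|$. At the cost of the factor $4t+1$, we may therefore assume that $X$ is initially deterministic, say $X=0$.

If $C_1$ is large, Proposition~\ref{prop:hole} at $z=2R$ gives $\rho_t(X\le R)\le Ce^{-\theta R}$. When $R<X\le t$, the site $y$ in~\eqref{eq:dense} satisfies $0<y<X\le t$. Summing (i) over these $y$ proves~\eqref{eq:dense}.

Next, merge the given cells in pairs repeatedly. This produces nested partitions into cells of length $R=r,2r,\dots,N$, where $N\in[n,2n)$. For a cell $I=[a,a+R)$ put $F_I=B(a-2R,R)$, and let
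\[
f_R(t)=\sum_{|I|=R}\|(\id-\cD_{F_I})(\Pi_I\rho_t\Pi_I)\|_1 .
\]
Fix $t\ge5C_1R$. Let $I^+=[a-R/2,a+3R/2)$ and $\omega^I=\Pi_{I^+}\rho_t\Pi_{I^+}$, and denote by $\omega^I_s$ its evolution through the next $s$ layers. For $s\le R/2$ we have $\Pi_I\rho_{t+s}\Pi_I=\Pi_I\omega^I_s\Pi_I$. Since $\Pi_I$ is supported to the right of $F_I$,
\[
f_R(t+s)\le\sum_I\|\omega^I_s-\cD_{F_I}\omega^I_s\|_1 .
\]

The traces of the operators $\omega^I$ add up to $2$, and $B(a-2R,3R/2)\subset[X-5R,X]$ when $X\in I^+$. Apply Corollary~\ref{cor:bulk} to each normalized $\omega^I$. By~\eqref{eq:dense} with $5R$ in place of $R$, the weighted average of the corresponding values of $\eta$ is at most $C/R$. Jensen's inequality gives
\[
\E_{s,s'}f_R(t+s+s')\le CR^{-1/256}.
\]
We sum this over $t\in[t_0-R/2,t_0+n)$, which is allowed if $C_*=10C_1+1$. The result is
\[
\sum_{t_0\le t<t_0+n}f_R(t)\le CnR^{-1/256}.
\]

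Finally, for a cell $[a,a+r)$ of the finest partition, the sets $F_I$ over all cells $I$ containing it cover $[a-3n,a-r)$. Passing to the diagonal blocks of the finest partition does not increase the trace norm. Hence $\Delta_{r,n}(\rho_t)\le2\sum_Rf_R(t)$, and (iii) follows. \qed

\subsection{Loss of memory behind the front: Proof of Theorem~\ref{th:erg}}
Fix $K\ge C_*+1$ and let $\|Q\|\le1$. The operator $M_nQ$ has range at most $Cn$. Keeping only the diagonal blocks of a state $\rho$, for a uniformly shifted partition of the values of $X$ into intervals of length $n^3$, therefore changes $\rho(M_nQ)$ on average by $O(1/n)$. So it suffices to show that $\rho(M_nQ)$ is within $o(1)$ of a number independent of $\rho$, when $\rho$ is supported on $n^3$ consecutive values of $X$.

\emph{Step 1: a renewal decomposition.} Fix a power of two $r\ge4$, and take $m,\delta$ from Lemma~\ref{lem:iso} with $L=2r$. Choose a uniform even residue modulo $4r$. For each $a$ in this class, call $I=[a,a+r)$ a target, and attach to it the interval $J=[a-r,a+r)$. Apply Lemma~\ref{lem:iso} to these intervals, and write $I\in\cS$ when $J\in\cS$. Every site lies in a target $I\in\cS$ with probability exactly $\delta/4$. With $\Pi'=1-\sum_{I\in\cS}\Pi_I$, define
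\[
\mathsf R\omega=\E\sum_{I\in\cS}\Psi_\cS(\Pi_I\omega\Pi_I),\qquad
\mathsf F\omega=\E\,\Psi_\cS(\Pi'\omega\Pi'),\qquad
\mathsf E=P_m-\mathsf R-\mathsf F .
\]

The map $\mathsf F^*$ is completely positive, commutes with even translations and satisfies $\mathsf F^*1=1-\delta/4$. Hence
\[
Q_i:=(\mathsf F^*)^iQ\in\fA_{n+2im},\qquad\|Q_i\|\le(1-\delta/4)^i .
\]
A block $\Pi_y\omega\Pi_{y'}$ contributes to $\mathsf E\omega$ only when a boundary bond of some $I\in\cS$ separates $y$ from $y'$. This has probability at most $\delta|y-y'|/r$, so
\begin{equation}\label{eq:E}
\|\mathsf E\omega\|_1\le\delta\kappa(\omega)/r .
\end{equation}
Fix $k\ge1$, and let $n\ge2km+r$. For even $t\ge km$,
\begin{equation}\label{eq:ren}
\rho_t(Q)=\rho_{t-km}(Q_k)+\sum_{i<k}\tr\big(Q_i\,(\mathsf R+\mathsf E)\rho_{t-(i+1)m}\big).
\end{equation}

\emph{Step 2: a renewal erases the past.} Let $\omega$ be a state, and let $I=[a,a+r)\in\cS$. In $\cD_{[a-3n,a-r)}(\Pi_I\omega\Pi_I)$, the interval $J$ is active and everything to its right is empty. Now apply $\Psi_\cS$. It puts $J$ in the state $\pi_J^*$ and keeps the right side empty. On the left it preserves the maximally mixed state, except within distance $m$ of $a-3n$. So the resulting marginal on $[a-3n+m,\infty)$ is
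\[
\omega(\Pi_I)\ \pi_{[a-3n+m,\,a-r)}\otimes\pi_J^*\otimes(\text{empty}).
\]

For $i<k$ the operator $\Pi_JQ_i\Pi_J$ is supported in this half-line. The expectation of $Q_i$ is therefore $\omega(\Pi_I)\lambda_i$, where $\lambda_i$ does not depend on $\omega$, $\cS$ or $a$. It follows that
\begin{equation}\label{eq:R}
\big|\tr(Q_i\mathsf R\omega)-\tfrac\delta4\lambda_i\big|\le\delta\,\|Q_i\|\ \E\Delta_{r,n}(\omega),
\end{equation}
where the partition in $\Delta_{r,n}$ is the one that contains the targets.

Average~\eqref{eq:ren} over even $t\in[2Kn,2(K+1)n)$. Using~\eqref{eq:E}, \eqref{eq:R} and parts (ii) and (iii) of Theorem~\ref{th:front}, we get
\[
\Big|\rho(M_nQ)-\frac\delta4\sum_{i<k}\lambda_i\Big|\le(1-\delta/4)^k+C\delta r^{-1/256}\sum_{i<k}(1-\delta/4)^i\le(1-\delta/4)^k+Cr^{-1/256}.
\]
The constant $C$ does not depend on $r$ or $k$. Choosing $r$, then $k$, and then $n$ large completes the proof. \qed

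\subsection{The Poisson equation: Proof of Corollary~\ref{cor:poi}}
Let $Q_0=Q\in\fA_n$ with $n\ge1$, and put $n_i=(4K+5)^in$. Theorem~\ref{th:erg} provides scalars $\lambda_i$ such that
\[
Q_{i+1}:=M_{n_i}Q_i-\lambda_i\in\fA_{n_{i+1}},\qquad\|Q_{i+1}\|\le\eps_{n_i}\|Q_i\| .
\]
Thus $\|Q_i\|$ and $|\lambda_i|$ decay faster than any power of $n_i$. Since $1-\cP^k=(1-\cP)\sum_{j<k}\cP^j$, we can write
\[
Q_i-M_{n_i}Q_i=u_i-\cP u_i,\qquad u_i\in\fA_{n_{i+1}},\quad \|u_i\|\le Cn_i\|Q_i\| .
\]
Summing over $i$ gives $Q-\sum_i\lambda_i=u-\cP u$. This implies the convergence of the averages for $Q$ of finite range. The general case follows by approximation, because $\cP$ is a contraction. \qed

\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{th:1}}
We combine Gordin's corrector~\cite{Gordin} with a second-order expansion of the twisted evolution, as is done for quantum walks in~\cite{AVWW}. Let $\rho$ be the pure state of $O_0$. Since $\rho_t(X\le y-1)\le\rho_{t+1}(X\le y)\le\rho_t(X\le y+1)$, it suffices to consider even times.

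\emph{Step 1: mean and variance.} Write $\bU=\bV_1\bV_0=\sum_{|j|\le2}\bU_j$, where $\bU_j=\sum_y\Pi_{y+j}\bU\Pi_y$. For real $\alpha$ define
\[
\cP_\alpha Q=e^{-i\alpha X}\cP(e^{i\alpha X}Q)=\sum_{|j|\le2}e^{i\alpha j}\,\E[\bU_j^*Q\bU].
\]
This map is a contraction, and
\[
\cP_\alpha=\cP+i\alpha\cP'-\tfrac12\alpha^2\cP''+O(|\alpha|^3),
\]
where $\cP'$ and $\cP''$ are bounded and map $\fA_n$ into $\fA_{n+4}$. From $\bU_j^*X=(X+j)\bU_j^*$ we get, with $b=\cP'1$,
\begin{equation}\label{eq:PX}
\cP(XQ)=X\cP Q+\cP'Q,\qquad\cP(X^2)=X^2+2Xb+\cP''1 .
\end{equation}

The operator $b=\cP X-X$ is self-adjoint and of finite range. By Corollary~\ref{cor:poi}, $b-a=u-\cP u$, where $a=\nu(b)$ and $u$ can be taken self-adjoint. The iterated commutators of $X$ with $u$ belong to $\fA$, so $u$ preserves the domain of $X^2$. Put
\[
Y=X+u,\qquad\Xi=\bU^*Y\bU-Y-a,\qquad\Gamma=\E\,\Xi^2 .
\]
Then $\Xi$ is bounded and $\E\,\Xi=0$. Hence $\cP Y=Y+a$ and $\cP(Y^2)=(Y+a)^2+\Gamma$.

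Let $g=\frac12\cP''1+\cP'u-au\in\fA$. Writing $Y^2=X^2+2Xu+u^2-[X,u]$ and using~\eqref{eq:PX}, we find
\begin{equation}\label{eq:Gamma}
\Gamma=2g-a^2+(\cP-1)\big(u^2-[X,u]\big),\qquad\text{so that}\qquad\nu(\Gamma)=2\nu(g)-a^2 .
\end{equation}
Moreover,
\[
\rho_{2n}(Y)=\rho(Y)+an,\qquad\rho_{2n}\big((Y-an)^2\big)=\rho(Y^2)+\sum_{k<n}\rho(\cP^k\Gamma)=n\nu(\Gamma)+o(n).
\]
As $u$ is bounded, the claims on the mean and the variance hold with $v=a/2$ and $\sigma^2=\nu(\Gamma)/2$.

\emph{Step 2: the limit law.} Fix $\eta>0$. Approximating $g$ by an operator of finite range, we obtain from Corollary~\ref{cor:poi} some $w\in\fA$ with $\|g-\nu(g)-w+\cP w\|\le\eta$. Set
\[
Q_\alpha=1+i\alpha u-\alpha^2w,\qquad\lambda_\alpha=1+i\alpha a-\alpha^2\nu(g).
\]
The terms of first order in $\cP_\alpha Q_\alpha-\lambda_\alpha Q_\alpha$ cancel, and the term of second order is $-\alpha^2(g-\nu(g)-w+\cP w)$. Thus
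\[
\|\cP_\alpha Q_\alpha-\lambda_\alpha Q_\alpha\|\le\eta\alpha^2+C_\eta|\alpha|^3\qquad(|\alpha|\le1).
\]

Take $\alpha=\phi/\sqrt n$ with $\phi$ fixed. Then $|\lambda_\alpha|^k$ is bounded for $k\le n$, and telescoping gives
\[
\limsup_{n\to\infty}\|\cP_\alpha^n1-\lambda_\alpha^n\|\le C_\phi\,\eta .
\]
Here $\eta$ is arbitrary and $\lambda_\alpha$ does not depend on it. Since $\rho_{2n}(e^{i\alpha X})=\rho(e^{i\alpha X}\cP_\alpha^n1)$, we conclude from~\eqref{eq:Gamma} that
\[
\rho_{2n}\big(e^{i\phi(X-an)/\sqrt n}\big)\longrightarrow e^{-\phi^2\nu(\Gamma)/2}.
\]

\emph{Step 3: positivity of $v$ and $\sigma$.} Proposition~\ref{prop:hole} at $z=\lfloor\gamma t/(2\theta)\rfloor$ shows that $\rho_t(X\le z/2)\to0$. Hence $v>0$, that is, $a>0$.

By the summability in Corollary~\ref{cor:poi}, we can write $u=u'+u''$, where $u'\in\fA_n$ for some $n$ and
\[
\sum_j\sup_y\|\Pi_yu''\Pi_{y+j}\|\le a/52 .
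\]
Since $\bU$ has five nonzero diagonals, there are deterministic numbers $\beta_j\ge0$ with $\sum_j\beta_j\le a/2$ such that
\[
\|\Pi_y(\bU^*u''\bU-u'')\Pi_{y+j}\|\le\beta_j\qquad\text{for all }y,j.
\]

Fix $y$. With probability at least $\eps^{3n+2}$, every gate of $\bU$ that meets $[y-2n,y+n]$ is the identity. Each of $\Pi_y$ and $\Pi_y(X+u')$ is an operator on this interval tensored with $Z_{(y+n,\infty)}$. On this event they therefore commute with $\bU$, and
\[
\Pi_y\Xi=-a\Pi_y+\Pi_y(\bU^*u''\bU-u'').
\]
For a unit vector $\psi\in\cH_0$, put $p_y=\|\Pi_y\psi\|$. Young's inequality gives
\[
\langle\psi,\Gamma\psi\rangle=\sum_y\E\|\Pi_y\Xi\psi\|^2\ge\eps^{3n+2}\sum_y\Big[\Big(ap_y-\sum_j\beta_jp_{y+j}\Big)^{+}\Big]^2\ge\eps^{3n+2}a^2/4 .
\]
The functional $\nu$ is positive and normalized, being a limit of averages of powers of $\cP$. Hence $\sigma^2=\nu(\Gamma)/2>0$. \qed

\subsection{Proof of Theorem~\ref{th:2}}
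By reflection it suffices to treat $x\ge0$, where the second factor in the statement tends to $1$ uniformly. All error terms below are uniform in $x\ge0$.

Let $\mathrm{ad}$ be the map $[O',\cdot]$ on $\fh$, and let $M=\frac12\mathrm{ad}^*\mathrm{ad}$, placed at $x$. Then $\mathcal C(x,t)=\rho_t(M)$. We have $Me=0$. We also have $\pi_{\{x\}}(M)=1$, because $O'$ is traceless and normalized.

Let $R=4\lfloor t^{1/4}\rfloor$ and $t'=t-R/2$. Let $G$ be the dual evolution of $M$ through the layers from $t'$ to $t-1$, so that $\rho_t(M)=\rho_{t'}(G)$. It is supported in $B(x,R/2)$ and satisfies $0\le G\le\|M\|A_{B(x,R/2)}$. In particular it commutes with $\Pi=\Pi_{(x+2R,\infty)}$. Put $\omega=\Pi\rho_{t'}\Pi$. Since $R=o(\sqrt t)$ and $\sigma>0$, Theorem~\ref{th:1} gives
\begin{gather*}
|\mathcal C(x,t)-\omega(G)|\le\|M\|\,\rho_{t'}(x-R\le X\le x+2R)=o(1),\\
\tr\omega=\Phi\Big(\frac{vt-x}{\sigma\sqrt t}\Big)+o(1).
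\end{gather*}

It remains to show that $\omega(G)=\tr\omega+o(1)$. Let $y\in B(x,3R/2)$ and $\ell=\lceil\sqrt R\rceil$. If $y$ lies to the right of the support of $O_0$, then $\omega(\xi_y>\ell)\le Ct^2e^{-\theta\ell}$ by Theorem~\ref{th:front}(i). Otherwise $|y|=O(R)$, and for large $t$ the same bound follows from Proposition~\ref{prop:hole}. The sum of these bounds over $y$ is $o(1)$.

Apply Corollary~\ref{cor:bulk} to $\omega/\tr\omega$ (there is nothing to prove if $\omega=0$), and multiply by $\tr\omega\le1$. We obtain a time $s\le R/2$ with
\[
\|\omega_s-\cD_{B(x,R)}\omega_s\|_1=o(1).
\]
A state that is maximally mixed on $B(x,R)$ is still maximally mixed at $x$ after $R/2-s$ further layers. Therefore $\omega(G)=\pi_{\{x\}}(M)\tr\omega+o(1)$, as required. \qed

\end{document}
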